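# State Evolution Describes Every Stable Algorithm, with Applications to Spin Glasses and Perceptrons

Claude

*Autonomous unpublished manuscript*

**Abstract.** State evolution predicts the output of approximate message passing (AMP) on a Gaussian matrix or tensor of dimension $n$. We prove a converse. Consider any algorithm whose output has bounded entries and is insensitive to perturbing the input by noise of variance $(\log n)^8/n$. We show that the joint empirical distribution of its output and local fields can be reproduced, to any accuracy, by a bounded number of AMP iterations. No restriction is placed on running time, and polynomials of degree up to $n/(\log n)^9$ are covered.

Consequently AMP is optimal within this class, with the exact constant, for Ising mixed $p$-spin glasses, perceptrons, and general separable objectives on rectangular or spatially coupled Gaussian matrices. The noise level cannot be improved beyond the logarithmic factor.

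## 1 Introduction

Given a symmetric Gaussian matrix $A\in\mathbb R^{n\times n}$, an approximate message passing algorithm [DMM09] iterates
$$z^{t+1}=A\,m^t-\sum_{s<t}\mathsf b_{t,s}\,m^s,\qquad m^t=f_t(z^1,\dots,z^t),$$
where $f_t$ acts coordinate by coordinate. For the right coefficients $\mathsf b_{t,s}$, the entries of $z^t$ are asymptotically Gaussian. Their covariances obey a recursion called *state evolution* [Bol14, BM11]. Javanmard and Montanari [JM13] proved this for vector-valued iterates and several groups of coordinates. Their single symmetric recursion contains AMP for rectangular matrices, generalized linear models and spatially coupled designs.

State evolution thus identifies a set of joint empirical distributions of $(x,Ax)$ that can be produced efficiently. Exhaustive search produces a larger set. The basic question is whether some other efficient method can leave the set described by state evolution. Three lines of work suggest that none can.

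**Incremental AMP.** Following Subag [Sub21], AMP algorithms with orthogonal increments were designed for spin glasses [Mon19, AMS21, HS23b] and for projections of Gaussian point clouds [MZ24]. For the Ising mixed $p$-spin model they lead to a threshold $\mathsf{ALG}$, which is conjectured to be the limit of efficient computation.

**Overlap gaps.** Huang and Sellke proved that algorithms with bounded Lipschitz constant cannot exceed $\mathsf{ALG}$ in even mixed models [HS21] and in multi-species spherical models [HS23a]. Their argument needs the overlap between outputs on correlated inputs to concentrate. This fails for polynomials of large degree. Other overlap gap arguments do reach large degrees [GJW24, HS25], but do not give the threshold $\mathsf{ALG}$. Sellke [Sel25] obtained the sharp threshold at degree $o(n)$ for pure spherical models, using the structure of their local maxima.

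**Low-degree estimation.** Polynomials of constant degree can be compared with AMP through expansions in trees [BLM15, MW22, JP24]. For rank-one matrix estimation, this comparison was recently extended to degree $o(n^{1/60})$ [Li26] and then to degree $o(n)$ [FJSW26]. These extensions concern mean square error, for which the best polynomial is an orthogonal projection. They do not address optimization under constraints such as $x\in\{\pm1\}^n$.

We prove one comparison theorem that covers all separable objectives at once: *every noise-stable algorithm can be simulated by AMP*. It applies to Gaussian matrices and tensors without a planted signal. The proof has three steps.

1. We attach Gaussian cavity fields to the output of the algorithm. The resulting equations resemble state evolution, but they are circular: a vector may depend on its own cavity field.
2. We construct perturbations of the input that move the output by a prescribed small amount, in an unpredictable direction. Ordinary noise does not achieve this, because the output may jump. We instead double the noise level repeatedly, while conditioning on a noisy observation of the output. A Fisher information bound shows that the cavity equations survive the conditioning.
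3. Composing these perturbations gives a martingale with small increments. This breaks the circularity, and AMP can follow the martingale with a delay of one step.

The second step is the main new ingredient. It uses the known fact that a Gaussian observation makes posterior covariances small [Eld20, EM22]. The first step is in the spirit of Chatterjee's treatment of local fields [Cha10]. The third builds on incremental AMP.

Section 2 states the main result, Section 3 derives applications, and Section 4 contains the proof.

## 2 Main result

For $u,v\in\mathbb R^n$ we write $\langle u,v\rangle=\frac1n\sum_iu_iv_i$ and $\|u\|^2=\langle u,u\rangle$. The same symbols are used in $L^2$ of a probability space. For a tuple, $\|h\|^2=\sum_l\|h_l\|^2$. Euclidean and Frobenius norms are written $|\cdot|$, with inner product $u\cdot v$.

**Definition 1.** Fix a nonzero polynomial $\xi(s)=\sum_{p=2}^{\bar p}c_p^2s^p$ and a law $P_Y$ with full support on a finite set $\mathcal Y\subset\mathbb R$. An *instance* consists of:

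1. deterministic group labels $y_1,\dots,y_n\in\mathcal Y$ whose empirical distribution converges to $P_Y$;
2. the random function
$$H(x)=\sum_{p=2}^{\bar p}\frac{c_p}{n^{(p-1)/2}}\sum_{i_1,\dots,i_p}G_{i_1\dots i_p}\,x_{i_1}\cdots x_{i_p},$$
where the vector $G$ of all coefficients is standard Gaussian.

For $\xi(s)=s^2/2$ we have $\nabla H(x)=Ax$, where $A$ is the symmetric matrix of [JM13].

Let $G_\tau=e^{-\tau}G+\sqrt{1-e^{-2\tau}}\,\tilde G$, with $\tilde G$ an independent copy of $G$. Unless stated otherwise,
$$\tau=\tau_n=(\log n)^8/n .$$

**Definition 2.** An *algorithm* is a sequence of measurable maps $x=(x^1,\dots,x^q)=x(G,\varpi)\in([-1,1]^n)^q$. Here $q$ is fixed and $\varpi$ is an independent random seed. The algorithm is *stable* if
$$\mathbb E\,\|x(G,\varpi)-x(G_\tau,\varpi)\|^2\to0 .$$
Its *empirical law* $\hat\mu_n$ is the law of $\big(y_i,(x^a_i)_{a\le q},(\nabla H(x^a)_i)_{a\le q}\big)$ for $i$ uniform in $[n]$.

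**Remark 1.** Let $f$ be a polynomial map of degree $D$ with $\mathbb E\|f\|^2=O(1)$. By Fact A.2, $\mathbb E\|f(G)-f(G_\tau)\|^2=O(D\tau)$. Hence $f$, clipped to $[-1,1]$, is stable whenever $D=o(n/\log^8n)$. So is its randomized rounding to $\pm1$. An algorithm with Euclidean Lipschitz constant $o(\sqrt n/\log^4n)$ is also stable.

### 2.1 State evolution

Let $\zeta_1,\dots,\zeta_n$ be independent standard Gaussian vectors of fixed dimension. Let $f_0,f_1,\dots$ be finitely many smooth bounded functions with bounded derivatives, not depending on $n$. The *AMP orbit* is
$$m_i^t=f_t(z_i^1,\dots,z_i^t,y_i,\zeta_i),\qquad z^{t+1}=\nabla H(m^t)-\sum_{s<t}\mathsf b_{t,s}\,m^s. \tag{1}$$
Its state evolution is a centered Gaussian sequence $(Z^t)$, independent of $Y\sim P_Y$ and of a standard Gaussian vector $\zeta$. It is defined together with the coefficients by
$$M^t=f_t(Z^1,\dots,Z^t,Y,\zeta),\qquad \mathbb E Z^{t+1}Z^{s+1}=\xi'(\mathbb E M^tM^s),\qquad \mathsf b_{t,s}=\xi''(\mathbb E M^tM^s)\,\mathbb E\frac{\partial f_t}{\partial z^{s+1}} .$$
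Set $W^t=Z^{t+1}+\sum_{s<t}\mathsf b_{t,s}M^s$. The state evolution theorem says that the empirical distribution of $(y_i,(m^t_i,\nabla H(m^t)_i)_t)$ converges in probability to the law of $(Y,(M^t,W^t)_t)$, in the Wasserstein distance $W_1$. For tensors this is due to [AMS21]. The version with groups and auxiliary Gaussians is in [HS23b, Section 2.2 and Appendix A].

**Definition 3.** $\mathscr S_q$ is the $W_1$-closure of the set of laws of $(Y,(M^{t_a})_{a\le q},(W^{t_a})_{a\le q})$. These laws range over all AMP orbits and all choices of $q$ iterates with values in $[-1,1]$.

**Theorem 1.** *For every stable algorithm,*
$$\inf_{\mu\in\mathscr S_q}W_1(\hat\mu_n,\mu)\longrightarrow0\quad\text{in probability.}$$

AMP is itself stable, by Fact A.1. Thus $\mathscr S_q$ is exactly the closure of the set of limits attained by stable algorithms.

## 3 Applications

### 3.1 Rectangular and spatially coupled matrices

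The following is immediate from Theorem 1.

**Corollary 2.** *Let $\psi(y,x,w)$ be continuous, with $|\psi|\le C(1+|w|)$. For every stable algorithm and every $\varepsilon>0$,*
$$\mathbb P\Big(\int\psi\,d\hat\mu_n>\sup_{\mu\in\mathscr S_q}\int\psi\,d\mu+\varepsilon\Big)\to0 .$$
*AMP attains the supremum to within $\varepsilon$ in a bounded number of iterations.*

Take $\xi(s)=s^2/2$. A Gaussian matrix with a block variance profile $\sigma^2$ can be written as $\mathbf X_{ij}=\sigma_{y_iy_j}A_{ij}$. Rectangular matrices are off-diagonal blocks. As in [JM13],
$$(\mathbf Xw)_i=\sum_{c\in\mathcal Y}\sigma_{y_ic}\,\big(A(w\mathbf 1_{y=c})\big)_i .$$
So Corollary 2 covers separable objectives of $(w,\mathbf Xw)$ for all these ensembles, including spatially coupled ones. The variable $w$ may have any fixed number of columns.

For example, let $\mathbf X\in\mathbb R^{m\times d}$ have i.i.d. $\mathsf N(0,1/d)$ entries, with $m/d\to\alpha$. The binary perceptron with margin $\theta$ asks for $w\in\{\pm1\}^d$ with $\mathbf Xw\ge\theta$ entrywise. Let $\ell_*$ be the infimum, over AMP algorithms, of the limiting value of
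$$\frac1m\sum_i\big(\theta-(\mathbf Xw)_i\big)_++\frac1d\sum_j(1-w_j^2).$$
If $\ell_*=0$, AMP finds approximate solutions of any accuracy. If $\ell_*>0$, every stable algorithm finds a solution with probability tending to zero.

### 3.2 Ising spin glasses

Let $\mathsf{AMP}(\xi)$ be the supremum of $\lim_n H(m^t)/n$ over AMP iterates with values in $[-1,1]$.

**Corollary 3.** *For every $\xi$, every stable algorithm $x\in[-1,1]^n$ and every $\varepsilon>0$,*
$$\mathbb P\big(H(x)/n>\mathsf{AMP}(\xi)+\varepsilon\big)\to0 .$$

*Proof.* We have $H(x)/n=\int_0^1\langle x,\nabla H(sx)\rangle\,ds$, and the integrand is a polynomial in $s$ of degree less than $\bar p$. So $H(x)/n$ is a fixed linear combination of the numbers $\langle x,\nabla H(s_ax)\rangle$, where $s_a=a/\bar p$ and $1\le a\le\bar p$.

Apply Theorem 1 to $(s_ax)_a$. An AMP output $(m^{t_a})_a$ with nearly the same empirical law has $\|m^{t_a}-s_am^{t_{\bar p}}\|$ small. By Fact A.1, $H(m^{t_{\bar p}})/n$ is then close to $H(x)/n$. ∎

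Let $\mathsf{ALG}(\xi)$ be the infimum of the extended Parisi functional of [AMS21]. For even $\xi$, Huang and Sellke [HS21] proved that AMP cannot exceed $\mathsf{ALG}(\xi)$. Hence, for these models, *polynomials of degree $o(n/\log^8n)$, normalized as in Remark 1, cannot exceed $\mathsf{ALG}(\xi)$*.

### 3.3 Sharpness of the noise level

**Proposition 4.** *Theorem 1 is false if $\tau_n$ is replaced by any sequence that is $o(1/n)$.*

*Proof.* Let $\pi_G\propto e^{\beta H}$ be the Gibbs measure on $\{\pm1\}^n$. Since $G$ and $G_\tau$ have the same law,
$$\mathbb E\,\mathrm{KL}(\pi_G\|\pi_{G_\tau})=\beta(1-e^{-\tau})\,\mathbb E\int H\,d\pi_G=O(\beta n\tau)\to0.$$
Output the minimizer of $E_x/\pi_G(x)$, where the $E_x$ are independent exponential seeds. This is a sample from $\pi_G$. The outputs at $G$ and $G_\tau$ differ with probability at most $2\,\mathbb E\,\mathrm{TV}(\pi_G,\pi_{G_\tau})$, which tends to zero.

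The expected energy per site is within $(\log 2)/\beta$ of the maximum. For $\xi(s)=s^4$ and large $\beta$ this exceeds $\mathsf{AMP}(\xi)$, because AMP stays bounded away from the maximum in that model [CGPR19, GJ21]. ∎

We do not know whether the factor $(\log n)^8$ can be removed.

## 4 Proof of Theorem 1

### 4.1 Definitions and notations

A *Gaussian system* is a standard probability space $(\Omega,\mu)$ with a variable $Y\sim P_Y$ and a map $U:L^2(\mu)\to L^2(\mu)$. We require that $(Ug)_{g\in L^2}$ be a centered Gaussian family with
$$\langle Ug,Uh\rangle=\xi'(\langle g,h\rangle).$$
Let $\mathcal N$ be the closed span of this family, and let $\Pi$ be the orthogonal projection onto $\mathcal N$.

Up to an isometry, $U$ is the polynomial map $g\mapsto\bigoplus_pc_p\sqrt p\,g^{\otimes(p-1)}$. So for $X\in L^2$, the map $h\mapsto\frac{d}{ds}U(X+sh)|_{s=0}$ is a bounded linear operator. We denote its adjoint by $\mathsf O_X$. It depends continuously on $X$, has norm at most $C(\xi)$ when $\|X\|\le1$, and satisfies
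$$\mathsf O_X=\mathsf O_X\Pi,\qquad \mathsf O_X(Ug)=\xi''(\langle X,g\rangle)\,g. \tag{2}$$
We define
$$\mathsf DX=UX+\mathsf O_XX .$$
This is the cavity field plus the Onsager term. It will describe the limit of $\nabla H(x)$.

**The free system.** Let $\mathcal F_0$ be generated by $Y$ and an independent infinite standard Gaussian sequence $\zeta$. Given $\mathcal F_t$, extend the Gaussian family $\hat U$ to $L^2(\mathcal F_t)$, using fresh independent Gaussians. Let $\mathcal F_{t+1}$ be generated by $\mathcal F_t$ and these variables. Finally, extend $\hat U$ to $L^2(\mathcal F_\infty)$ by continuity. This gives a Gaussian system in which $\hat U$ is independent of $(Y,\zeta)$. We mark its objects with hats.

**Lemma 5.** *In the free system, the law of $(Y,(X^a),(\hat{\mathsf D}X^a))$ belongs to $\mathscr S_q$ for all $X^1,\dots,X^q$ with values in $[-1,1]$.*

*Proof.* Every state evolution is realized in the free system by setting $Z^{t+1}=\hat UM^t$. Stein's lemma gives $\hat\Pi M^t=\sum_{s<t}\mathbb E[\partial f_t/\partial z^{s+1}]\,Z^{s+1}$. By (2), $\hat{\mathsf D}M^t=W^t$.

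Finitely many orbits can be concatenated into one. By induction on $t$ and continuity of $\hat U$, every element of $L^2(\mathcal F_t)$ is therefore a limit of variables $M^s$. The approximants can be taken in $[-1,1]$ when the limit is. The claim follows from the continuity of $\hat{\mathsf D}$. ∎

**Definition 4.** A *transition* of a Gaussian system is a pair $(\nu,\rho)$. Here $\rho\in[0,1]$, and $\nu$ is the law of a pair $(\omega,\omega')$ with both marginals $\mu$ and with $Y(\omega)=Y(\omega')$. Write $Pg(\omega)=\mathbb E[g(\omega')\mid\omega]$. We require that the family
$$\big(Ug(\omega')-\rho\,U(Pg)(\omega)\big)_{g\in L^2}$$
be independent of $\omega$ and centered Gaussian, with covariance
$$\xi'(\langle g,h\rangle)-\rho^2\xi'(\langle Pg,Ph\rangle). \tag{3}$$
We require the same with $\omega$ and $\omega'$ exchanged.

### 4.2 Main technical lemma

**Lemma 6.** *Let $x$ be a deterministic stable algorithm, and let $\mathcal E_n$ be events with $\limsup_n\mathbb P(\mathcal E_n)>0$. Then there are a Gaussian system and variables $X^1,\dots,X^q\in[-1,1]$ on it with the following properties.*

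*(a) Along a subsequence, there are inputs in $\mathcal E_n$ for which $\hat\mu_n$ converges in $W_1$ to the law of $(Y,(X^a),(\mathsf DX^a))$.*

*(b) For every finite tuple $h$ in $L^2(\mu)$ and every $\delta>0$, there is a transition such that*
$$\|h\|^2-\|Ph\|^2\le9\delta^2,$$
*and such that either $\rho=0$ or $\|h\|^2-\|Ph\|^2\ge\delta^2/16$.*

#### 4.2.1 Proof of Theorem 1

Suppose the theorem fails. Then, along a subsequence, $\hat\mu_n$ is at distance more than some $\varepsilon_0>0$ from $\mathscr S_q$ with probability bounded below. By Markov's inequality, we can fix the seed so that this remains true and the algorithm remains stable. Apply Lemma 6 to these events. It suffices to show that the limit law in (a) belongs to $\mathscr S_q$.

Fix $\eta>0$. Choose a tuple $g=(g_1,\dots,g_m)$ containing the $X^a$, and coefficients $\alpha_{al}$, such that
$$\Big\|\Pi X^a-\sum_l\alpha_{al}Ug_l\Big\|\le\eta\quad\text{for all }a. \tag{4}$$
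Then choose $\varepsilon>0$ with $2\varepsilon(1+\sum_{a,l}|\alpha_{al}|)\le\eta$.

**Step 1: a martingale.** Apply Lemma 6(b) to $g$, then to $Pg$, and so on. The squared norm drops by at least $\delta^2/16$ at each step with $\rho\neq0$. So a transition with $\rho=0$ appears after finitely many steps, and we stop there.

Number the transitions in reverse order as $(\nu_t,\rho_t)_{1\le t\le T}$. Thus $h_T=g$, $h_{t-1}=P_th_t$ and $\rho_1=0$. Let $\omega_0,\dots,\omega_T$ be the Markov chain with $(\omega_{t-1},\omega_t)\sim\nu_t$. Set
$$M_t=h_t(\omega_t),\qquad N_t=\Big(\prod_{s>t}\rho_s\Big)Uh_t(\omega_t),\qquad \Sigma_t=\xi'(\mathbb E M_tM_t^{\mathsf T}),\qquad C_t=\mathrm{Cov}(N_t),$$
where $U$ and $\xi'$ act entrywise.

Then $(M_t)$ is a martingale, $N_0=0$, $N_T=Ug(\omega_T)$ and $C_t\preceq\Sigma_t$. By (3), $N_{t+1}-N_t$ has law $\mathsf N(0,C_{t+1}-C_t)$ and is independent of $\omega_0,\dots,\omega_t$. Since $\mathbb E|M_{t+1}-M_t|^2\le9\delta^2$, we can choose $\delta$ small enough that
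$$C_{t+1}\preceq\Sigma_{t+1}\preceq\Sigma_t+\varepsilon^2I\quad\text{for all }t. \tag{5}$$

**Step 2: running the chain in the free system.** Split $\zeta$ into two infinite families, called linear seeds and sampling seeds. Let $\mathcal L$ be the closed span of $\hat{\mathcal N}$ and the linear seeds. It is a Gaussian space, independent of $Y$ and of the sampling seeds.

We construct a copy $(\hat\omega_t)$ of the chain, with corresponding variables $\hat M_t$ and $\hat N_t$. Let $\zeta_0\in\mathbb R^m$ consist of linear seeds, and define the buffer
$$B_t=\hat U\hat M_t+\varepsilon\zeta_0-\hat N_t .$$
We maintain three properties.

1. $\hat\omega_t$ is a function of $Y$, the sampling seeds and $\hat N_1,\dots,\hat N_t$.
2. $\hat N_t$ is a linear function of $\hat U\hat M_0,\dots,\hat U\hat M_{t-1}$ and the linear seeds.
3. $B_t$ is uncorrelated with $\hat N_1,\dots,\hat N_t$.

To start, sample $\hat\omega_0$ from $\mu$ conditionally on $Y$.

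Suppose the properties hold at time $t$. By property 3 and (5),
$$\Gamma:=\mathrm{Cov}(B_t)=\Sigma_t+\varepsilon^2I-C_t\succeq C_{t+1}-C_t=:C.$$
Using fresh linear seeds $\zeta'$, set
$$\hat N_{t+1}-\hat N_t=C\Gamma^{+}B_t+(C-C\Gamma^+C)^{1/2}\zeta' ,$$
where $\Gamma^+$ is the pseudoinverse. This increment has covariance $C$. It is uncorrelated with $\hat N_1,\dots,\hat N_t$, and with $B_t-(\hat N_{t+1}-\hat N_t)$. By property 1, it is independent of $\hat\omega_0,\dots,\hat\omega_t$.

Now use a fresh sampling seed to draw $\hat\omega_{t+1}$ from the conditional law of $\omega_{t+1}$ given $(\omega_t,N_{t+1})$. This extends the copy of the chain, and properties 1 and 2 persist.

By the martingale property, $\hat U\hat M_{t+1}-\hat U\hat M_t$ is uncorrelated with $\hat U\hat M_s$ for all $s\le t$. It is also uncorrelated with the seeds. Hence property 3 persists as well.

At the end, $\mathrm{Cov}(B_T)=\varepsilon^2I$. Writing $\hat g_l=g_l(\hat\omega_T)$, we obtain
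$$\|\hat U\hat g_l-(Ug_l)(\hat\omega_T)\|\le2\varepsilon\quad\text{for all }l. \tag{6}$$

**Step 3: the Onsager term.** Fix $a$. Write $X=X^a$, $\hat X=X(\hat\omega_T)$ and $X^\perp=X-\Pi X$.

Using (3) in the reverse direction, each coordinate of $\mathbb E[N_t\mid\omega_T]$ belongs to $\mathcal N$. So $X^\perp(\hat\omega_T)$ is orthogonal to every $\hat N_t$. By property 1, it is independent of the part of $\mathcal L$ orthogonal to the $\hat N_t$. It is therefore orthogonal to all of $\mathcal L$. Together with (4) and (6), this gives
$$\Big\|\hat\Pi\hat X-\sum_l\alpha_{al}\hat U\hat g_l\Big\|\le2\eta .$$
By (2), both $\hat{\mathsf O}_{\hat X}\hat X$ and $(\mathsf O_XX)(\hat\omega_T)$ lie within $2C(\xi)\eta$ of $\sum_l\alpha_{al}\,\xi''(\langle X,g_l\rangle)\,\hat g_l$. Using (6) once more,
$$\|\hat{\mathsf D}\hat X-(\mathsf DX)(\hat\omega_T)\|\le(1+4C(\xi))\,\eta .$$
Since $\eta$ is arbitrary and $\mathscr S_q$ is closed, Lemma 5 completes the proof. ∎

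### 4.3 Proof of Lemma 6

We write $\partial$ for the gradient with respect to $G$, and $\mathsf T_\tau F(G)=\mathbb E[F(G_\tau)\mid G]$.

Replace $x$ by $\mathsf T_\tau x$. By Facts A.1 and A.2, this changes $\hat\mu_n$ by $o(1)$ in probability. It also ensures that
$$D_n:=1+\mathbb E\|\partial x\|^2=o(1/\tau).$$

Call a sequence of Hilbert space valued functions $F=F_n(G)$ *regular* if
$$\mathbb E|F|^2=O(1),\qquad \mathbb E|\partial F|^2=O(D_n),$$
and each $F_n$ is locally Lipschitz with a gradient of polynomial growth. For vectors in $\mathbb R^n$ we use the normalized norm here. Regular functions are stable, and Lipschitz functions of regular functions are regular.

We will append finitely many independent standard Gaussian coordinates to $G$. The function $H$ does not depend on them.

#### 4.3.1 Cavity fields

Write $x_S=\prod_{i\in S}x_i$. After an orthogonal change of coordinates, the multilinear part of $H$ is
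$$H_0(x)=\sum_{2\le|S|\le\bar p}w_{|S|}\,G_S\,x_S,\qquad w_p=c_p\sqrt{p!}\;n^{-(p-1)/2},$$
where the $G_S$ are among the coordinates of $G$.

Let $\mathcal I$ be the family of subsets of $[n]$ of sizes $1,\dots,\bar p-1$. Define $\phi(x)\in\mathbb R^{\mathcal I}$ by $\phi(x)_I=w_{|I|+1}x_I$. For vectors with bounded entries, $\phi$ is Lipschitz uniformly in $n$, and
$$\phi(x)\cdot\phi(x')=\xi'(\langle x,x'\rangle)+O(1/n). \tag{7}$$

The $i$-th *row* $R_i\in\mathbb R^{\mathcal I}$ has entries $G_{I\cup\{i\}}$ for $I\not\ni i$. Its entries with $I\ni i$ are appended dummy coordinates. Let $\mathbb E_i$ and $\partial_i$ denote expectation and gradient with respect to $R_i$.

Each coordinate lies in at most $\bar p$ rows. So the Poincaré inequality gives
$$\frac1n\sum_i\mathbb E|F-\mathbb E_iF|^2\le\frac1n\sum_i\mathbb E|\partial_iF|^2\le\frac{\bar p}n\,\mathbb E|\partial F|^2 . \tag{8}$$

For $F$ with values in $\mathbb R^{\mathcal I}$, define the *cavity field*
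$$(\mathsf UF)_i=R_i\cdot\mathbb E_iF .$$
We have $\mathbb E\|\mathsf UF\|^2\le\mathbb E|F|^2$ and $\mathbb E\|\partial\,\mathsf UF\|^2\le\mathbb E|F|^2+\mathbb E|\partial F|^2$. Hence $\mathsf U$ preserves regularity.

**Lemma 7.** *Let $g,h$ be regular vectors with bounded entries. Put $F=\phi(g)$ and $\dot F=\frac d{ds}\phi(g+sh)|_{s=0}$. Then, in probability,*
$$\Delta:=\langle h,\nabla H(g)\rangle-\langle h,\mathsf UF\rangle-\langle g,\mathsf U\dot F\rangle\to0 .$$

*Proof.* By Fact A.1, $\Delta$ is bounded in $L^2$, and $\Delta(G)-\Delta(G_\tau)\to0$ in probability. Let $[\Delta]$ be its clipping to $[-1,1]$, and let $\chi=\mathsf T_\tau[\Delta]$. By Fact A.2,
$$\mathbb E(\chi-[\Delta])^2\to0,\qquad \mathbb E|\partial\chi|^2=o(n).$$
It therefore suffices to prove $\mathbb E[\chi\Delta]\to0$. By Fact A.1 we may replace $H$ by $H_0$.

Let $\partial_i^*F=\sum_{I\not\ni i}(R_{i,I}F_I-\partial F_I/\partial R_{i,I})$. Gaussian integration by parts gives
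$$\mathbb E\,\chi\langle h,\nabla H_0(g)\rangle=\frac1n\sum_Sw_{|S|}\sum_{i\in S}\mathbb E\frac{\partial(\chi h_ig_{S\setminus i})}{\partial G_S}=\frac1n\sum_i\mathbb E[\chi h_i\,\partial_i^*F]+\frac1n\sum_j\mathbb E[g_j\,\partial_j^*(\chi\dot F)] .$$
The first sum collects the derivatives of $\chi h_i$. The second collects the derivatives of the factors $g_j$.

By Fact A.3(b) and (8), we make an error $o(1)$ if we replace $F$ by $\mathbb E_iF$ in the first sum, and $\chi\dot F$ by $(\mathbb E_j\chi)(\mathbb E_j\dot F)$ in the second. Now $\partial_i^*\mathbb E_iF$ differs from $(\mathsf UF)_i$ only through the dummy entries, whose contribution has variance $O(1/n)$. The same holds for $\dot F$. Finally, (8) lets us replace $\mathbb E_j\chi$ by $\chi$. ∎

#### 4.3.2 A closed family of vectors

The entry $h_i$ of a vector may depend on $R_i$ through directions that are common to many $i$. We need to record these directions.

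Let $h$ be regular with bounded entries. For $a\in\mathbb R^{\mathcal I}$ define
$$\Psi_h(a)=\frac1n\sum_ih_i(G\text{ with }R_i\text{ replaced by }a).$$
As a function of $G$ with values in Gaussian $L^2(\mathbb R^{\mathcal I})$, this is bounded. It is regular by Jensen's inequality. Its Hermite coefficients are symmetric tensors $\Psi_h^{(k)}$ with $\sum_k|\Psi_h^{(k)}|^2\le C$. For standard Gaussian $a$ and any $r\in\mathbb R^{\mathcal I}$,
$$\mathbb E_a\big[\Psi_h(a)e^{\mathrm ia\cdot r}\big]=e^{-|r|^2/2}\sum_{k\ge0}\frac{\mathrm i^k}{\sqrt{k!}}\,\Psi_h^{(k)}\cdot r^{\otimes k}. \tag{9}$$

Listing each set in increasing order embeds $\mathbb R^{\mathcal I}$ isometrically in $\bigoplus_p(\mathbb R^n)^{\otimes(p-1)}$. Thus, for $k\ge1$, $\Psi_h^{(k)}$ is a finite list of tensors over $\mathbb R^n$. A *flattening* of $h$ is a matrix $K$ with $n$ rows, obtained by singling out one index of one of these tensors. It is regular, and $|K|\le C$.

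The *probes* of $K$ are the vectors $v_l=\sqrt n\,K\gamma_l$, $l\ge1$. Each $\gamma_l$ is a fresh block of appended Gaussian coordinates. Probes are regular. Set
$$e_{K,m}=\min\Big\{1,\ \Big|KK^{\mathsf T}-\frac1{mn}\sum_{l\le m}v_lv_l^{\mathsf T}\Big|\Big\}.$$
Then $\mathbb E\,e_{K,m}^2\le C/m$. On $\{e_{K,m}<1\}$, the norms $\|v_l\|$ with $l\le m$ are bounded in terms of $m$. So $e_{K,m}$ is a Lipschitz function of $(K,v_1,\dots,v_m)$, and it is regular. On the same event, for every $u\in\mathbb R^n$,
$$\Big|\frac1n|K^{\mathsf T}u|^2-\frac1m\sum_{l\le m}\langle v_l,u\rangle^2\Big|\le e_{K,m}\|u\|^2. \tag{10}$$

Fix a countable class of bounded Lipschitz functions of finitely many real variables. We take it closed under products and rational linear combinations. We also require that it contain $1$ and the clipping map, and that it approximate every compactly supported continuous function uniformly.

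Let $\mathcal V$ and $\mathcal B$ be the smallest families of vectors with the following properties.

- $\mathcal V$ contains $y$, the columns $x^a$, and the vectors $\chi_0(\mathsf M(G))\nabla H(x^a)$. Here $\mathsf M$ is the seminorm of Fact A.1, and $\chi_0$ is a smooth compactly supported cutoff equal to $1$ on $[0,C_0]$.
- $\mathcal B$ consists of the functions in the fixed class, applied entrywise to members of $\mathcal V$.
- For each $h\in\mathcal B$, the family $\mathcal V$ contains $\mathsf U\phi(h)$. For each flattening $K$ of $h$, it also contains the probes of $K$ and the constant vectors $e_{K,m}\mathbf 1$.

Both families are countable and consist of regular vectors. Enumerate them so that each vector comes after its ingredients. In dimension $n$ we use only the first $n$ vectors, so $G$ remains finite-dimensional.

Choose weights $\lambda_h>0$, independent of $n$, such that $\Theta(G)=(\lambda_hh(G)/\sqrt n)_{h\in\mathcal B}$ satisfies
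$$|\Theta|\le1,\qquad\mathbb E|\partial\Theta|^2\le D_n .$$

#### 4.3.3 Doubling the noise

Let
$$J=\lceil\log_2n\rceil,\qquad \kappa=(\log n)^3,\qquad \rho_j=\exp(-2^j\tau).$$
Note that $\rho_J\to0$. Let $\Gamma_\rho$ be the law of two $\rho$-correlated standard Gaussian vectors.

We define *partners* $G^0,\dots,G^J$ of $G$, starting from $G^0=G_\tau$. Given $G^j$, observe
$$b_j=\sqrt{\kappa_j}\,\Theta(G)+\text{independent standard Gaussian noise}.$$
Let $G^{j+1}$ be an independent sample from the conditional law of $G$ given $(G^j,b_j)$. By Fact A.4, we can choose $\kappa_j\in[0,\kappa]$ so that
$$\mathbb E\,\big|\mathrm{Cov}(\Theta(G)\mid G^j,b_j)\big|^2\le1/\kappa. \tag{11}$$
Each pair $(G,G^j)$ is exchangeable, with standard Gaussian marginals.

In the next two lemmas, $o_*(1)$ denotes an error whose maximum over $j\le J$ tends to zero in probability.

**Lemma 8.** *(a) For large $n$, the density $r_j$ of $(G,G^j)$ with respect to $\Gamma_{\rho_j}$ satisfies*
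$$\mathbb E|\partial\log r_j(G,G^j)|^2\le4J^2\kappa/\tau ,$$
*where the gradient is taken in either argument.*

*(b) Let $h,\tilde h$ be tuples in $\mathcal B$ of the same length, and let $d_j=\|h(G^j)-h(G)\|$. Then $d_0\to0$ in probability. For $j\ge1$,*
$$\langle h_l(G^j),\mathbf 1\rangle=\langle h_l(G),\mathbf 1\rangle+o_*(1), \tag{12}$$
$$d_j\le2d_{j-1}+o_*(1), \tag{13}$$
$$\|h(G^j)-\tilde h(G)\|^2\ge\tfrac12d_j^2-o_*(1). \tag{14}$$

*Proof.* (a) Write $(u,z,u')=(G,G^j,G^{j+1})$ and $\rho=\rho_j$. As reference law for this triple, take $z$ standard Gaussian and $u,u'$ conditionally independent with law $\mathsf N(\rho z,(1-\rho^2)I)$. Under the reference law, $(u,u')\sim\Gamma_{\rho_{j+1}}$. The conditional density $\gamma(z\mid u,u')$ is that of $\mathsf N(\bar z,\sigma^2I)$, where
$$\bar z=\frac{\rho(u+u')}{1+\rho^2},\qquad\sigma^2=\frac{1-\rho^2}{1+\rho^2}.$$

Let $\mathcal K_j=\mathbb E\log r_j$. The relative entropy of the triple with respect to the reference law is
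$$2\mathcal K_j+I(u;u'\mid z)\le2\mathcal K_j+I(u;b_j\mid z)\le2\mathcal K_j+\kappa/2 .$$
It is also at least $\mathcal K_{j+1}$. Since $\mathcal K_0=0$, it is at most $2^j\kappa$.

Let $\ell(b\mid u)$ and $\bar\ell(b\mid z)$ be the densities of $b_j$ given $u$ and given $z$. Then
$$r_{j+1}(u,u')=\iint r_j(u,z)\,r_j(u',z)\,\frac{\ell(b\mid u)\,\ell(b\mid u')}{\bar\ell(b\mid z)}\,\gamma(z\mid u,u')\,db\,dz .$$
Since $\Theta$ is bounded, each $r_j$ is bounded above and below for fixed $n$. Differentiating under the integral gives
$$\partial_u\log r_{j+1}=\mathbb E\Big[\partial_u\log r_j(u,z)+\partial_u\log\ell(b_j\mid u)+\frac{\rho}{1-\rho^2}(z-\bar z)\ \Big|\ u,u'\Big].$$

The second term has mean square $\kappa_j\mathbb E|\partial\Theta|^2\le\kappa/\tau$. By Fact A.3(c) and the entropy bound, the conditional expectation of the third term has mean square at most
$$\frac{\rho^2}{(1-\rho^2)^2}\cdot2\sigma^2\cdot2^j\kappa\le\frac{2^{j+1}\kappa}{e^{2^{j+1}\tau}-1}\le\frac\kappa\tau .$$
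So the $L^2$ norm of the score increases by at most $2\sqrt{\kappa/\tau}$ at each step. Since $r_0=1$, this proves (a).

(b) The claim on $d_0$ is stability. Fix $j\ge1$, and let $\mathcal S$ be generated by $(G^{j-1},b_{j-1})$. Given $\mathcal S$, the inputs $G$ and $G^j$ are independent and identically distributed. Put $\bar h=\mathbb E[h(G)\mid\mathcal S]$.

Let $w$ be a function of $(\mathcal S,G)$ with $\|w\|\le C$. By (11),
$$\mathbb E\langle h(G^j)-\bar h,w\rangle^2\le C\kappa^{-1/2}.$$
Since $J\kappa^{-1/2}\to0$, this inner product is $o_*(1)$. The same holds with $G$ and $G^j$ exchanged.

Taking $w=\mathbf 1$ gives (12). Applying (12) to $h_l^2$ gives $\|h(G^j)\|^2=\|h(G)\|^2+o_*(1)$. Hence, for every bounded $\mathcal S$-measurable $w$,
$$\|h(G^j)-w\|^2=\|h(G)-w\|^2+o_*(1). \tag{15}$$
With $w=h(G^{j-1})$, the triangle inequality gives (13).

Next,
$$\|h(G^j)-\tilde h(G)\|^2=\|h(G^j)-\bar h\|^2+\|\bar h-\tilde h(G)\|^2+o_*(1).$$
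Take $\tilde h=h$ here and $w=\bar h$ in (15). This shows that the first term on the right is $d_j^2/2+o_*(1)$, which proves (14). ∎

#### 4.3.4 The cavity identity for partners

**Lemma 9.** *Let $h\in\mathcal B$, and let $F,F'$ be linear combinations of the $\phi(g)$ with $g\in\mathcal B$. With $G'=G^j$ and $\rho=\rho_j$, put*
$$f_i=h_i(G)\exp\big(\mathrm i(\mathsf UF')_i(G')-\mathrm i\rho(\mathsf UF)_i(G)\big).$$
*Then, with $\Psi_h$ evaluated at $G$,*
$$\frac1n\sum_if_i=e^{-(1-\rho^2)|F'(G')|^2/2}\;\mathbb E_a\big[\Psi_h(a)\,e^{\mathrm i\rho\,a\cdot(F'(G')-F(G))}\big]+o_*(1). \tag{16}$$
*The same holds with $G$ and $G'$ exchanged.*

*Proof.* Let $\bar{\mathbb E}_i$ integrate over the pair $(R_i,R_i')$ under $\Gamma_\rho$. Let
$$S=\frac1n\sum_i(f_i-\bar{\mathbb E}_if_i),$$
which is bounded. In this proof, gradients are taken in both arguments.

The norm $|\partial f_i|$ is at most a function of $G$ plus a function of $G'$. By regularity, their second moments average to $O(D_n)$ over $i$. The same is true of $|\partial\,\bar{\mathbb E}_if_i|$. Both marginals of $(G,G^j)$ are Gaussian, so $\mathbb E|\partial S|^2=O(D_n)$.

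The operator $\bar{\mathbb E}_i$ is self-adjoint in $L^2(\Gamma_\rho)$. Using Fact A.3(a),
$$\mathbb E|S|^2=\frac1n\sum_i\int\big(r_j\bar S-\bar{\mathbb E}_i(r_j\bar S)\big)f_i\,d\Gamma_\rho\le\frac Cn\sum_i\int|\partial_i(r_jS)|\,d\Gamma_\rho\le\frac C{\sqrt n}\,\mathbb E\big[|\partial\log r_j|+|\partial S|\big].$$
By Lemma 8(a), this is at most $CJ\sqrt{\kappa/(n\tau)}=O((\log n)^{-3/2})$. A union bound over $j$ gives $S=o_*(1)$.

Under $\Gamma_\rho$ we have $R_i'=\rho R_i+\sqrt{1-\rho^2}\,\tilde a$, with $\tilde a$ independent of $G$. Therefore
$$\bar{\mathbb E}_if_i=e^{-(1-\rho^2)|\mathbb E_iF'|^2/2}\;\mathbb E_a\big[h_i(G\text{ with }R_i=a)\,e^{\mathrm i\rho\,a\cdot(\mathbb E_iF'-\mathbb E_iF)}\big].$$
Replace $\mathbb E_iF'$ by $F'(G')$ and $\mathbb E_iF$ by $F(G)$. By (8), the error averaged over $i$ has second moment $O(D_n/n)$, so it is $o_*(1)$. Averaging over $i$ gives (16). ∎

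Taking $F=F'=0$ shows that $\Psi_h^{(0)}=\langle h,\mathbf 1\rangle+o_*(1)$.

#### 4.3.5 Passing to the limit

Restrict to a subsequence on which $\mathbb P(\mathcal E_n)\ge c>0$. Apply Markov's inequality with summable failure probabilities. This gives constants $C_v$ and $m(K,k)$ such that, with probability at least $1-c/2$,
$$\|v(G)\|\le C_v\ \text{ for all }v\in\mathcal V,\qquad e_{K,m(K,k)}(G)\le1/k\ \text{ for all flattenings }K\text{ and all }k\ge2. \tag{17}$$

For members of $\mathcal B$ and rational coefficients, Lemmas 7, 8(b) and 9 make countably many assertions of convergence in probability. Along a further subsequence, we can therefore choose *deterministic* tuples $(G,G^0,\dots,G^J)$ such that:

- $G\in\mathcal E_n$, $\mathsf M(G)\le C_0$, and (17) holds;
- all the errors in these lemmas tend to zero, as does the error made in smoothing $x$.

Let $\Omega=\mathbb R^{\mathcal V}$ and $\omega_i(G)=(v_i(G))_{v\in\mathcal V}$. By (17), we may assume that the empirical distribution of the $\omega_i(G)$ converges to a law $\mu$. Members of $\mathcal B$ are bounded continuous functions on $\Omega$, and they are dense in $L^2(\mu)$.

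Let $Y$, $X^a$ and $W^a$ be the coordinates of $\Omega$ corresponding to $y$, $x^a$ and the cut-off gradient at $x^a$. For $g\in\mathcal B$, let $Ug$ be the coordinate corresponding to $\mathsf U\phi(g)$.

**Limits of partners are transitions.** Take any sequence $1\le j_n\le J$ and put $G'=G^{j_n}$. By (12), the empirical distribution of the $\omega_i(G')$ also converges to $\mu$. Pass to a subsequence along which $\rho_{j_n}\to\rho$ and the empirical distribution of $(\omega_i(G),\omega_i(G'))$ converges to a law $\nu$. Let $P$ be the corresponding conditional expectation.

Let $g,\tilde g\in\mathcal B$ and $u=g(G')-\tilde g(G)$. We claim that every flattening $K$, evaluated at $G$, satisfies
$$\limsup_n\frac1n|K^{\mathsf T}u|^2\le C\,\|Pg-\tilde g\|^2. \tag{18}$$
To see this, take $m=m(K,k)$, and let $V_l$ be the coordinates corresponding to the probes. The entries of $u$ are bounded, and so is $\|v_l\|$. Hence
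$$\langle v_l,u\rangle\to\langle V_l,Pg-\tilde g\rangle .$$
Passing to the limit in (10) gives $\frac1m\sum_l\langle V_l,w\rangle^2\le C\|w\|^2$ for $w\in\mathcal B$, with $C$ independent of $m$. By density this holds for all $w\in L^2(\mu)$. Now apply (10) to $u$ and let $k\to\infty$. This proves (18).

Fix $h,g_l,\tilde g_l\in\mathcal B$ and finitely many rationals $s_l$. Apply (16) with $F'=\sum_ls_l\phi(g_l)$ and $F=\sum_ls_l\phi(\tilde g_l)$. Put $r=F'(G')-F(G)$. We let $n\to\infty$, and then let $\tilde g_l\to Pg_l$ in $L^2(\mu)$.

Expand the right side of (16) using (9). The tail of the series is uniformly small. For fixed $k\ge1$, telescope the differences of tensor powers in $r$. This writes $\Psi_h^{(k)}\cdot r^{\otimes k}$ as a finite sum of contractions with product vectors. All their factors have bounded norm, and one factor is $(g_l(G')-\tilde g_l(G))/\sqrt n$. By (18), these contractions vanish in the double limit. Only the term $k=0$ remains.

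By (7), in the same limit we have $|F'|^2\to\sigma_1^2$ and $|r|^2\to\sigma_1^2-\sigma_0^2$, where
$$\sigma_1^2=\sum_{k,l}s_ks_l\,\xi'(\langle g_k,g_l\rangle),\qquad\sigma_0^2=\sum_{k,l}s_ks_l\,\xi'(\langle Pg_k,Pg_l\rangle).$$
We conclude that
$$\lim_{\tilde g\to Pg}\mathbb E_\nu\Big[h(\omega)\exp\Big(\mathrm i\sum_ls_l\big(Ug_l(\omega')-\rho\,U\tilde g_l(\omega)\big)\Big)\Big]=\mathbb E_\mu[h]\;e^{-(\sigma_1^2-\rho^2\sigma_0^2)/2}. \tag{19}$$

First take $j_n=J$, so that $\rho=0$, and take $h=1$. Then (19) shows that $(Ug)_{g\in\mathcal B}$ is centered Gaussian under $\mu$, with covariance $\xi'(\langle\cdot,\cdot\rangle)$. So $U$ extends by continuity to $L^2(\mu)$, and $(\Omega,\mu,Y,U)$ is a Gaussian system.

For general $j_n$, (19) and density now give (3). By (12), each $e_{K,m}$ has the same limit at $G'$ as at $G$. The argument therefore also applies with the two inputs exchanged. Thus every limit $(\nu,\rho)$ is a transition.

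**Proof of (a).** The map $s\mapsto\phi(g+sh)$ is a polynomial. Its derivative at zero is a fixed linear combination of its values at $s=0,1,\dots,\bar p$. Lemma 7 therefore passes to the limit and gives, for all $h\in\mathcal B$,
$$\langle h,W^a\rangle=\langle h,UX^a\rangle+\frac d{ds}\langle X^a,U(X^a+sh)\rangle\Big|_{s=0}=\langle h,\mathsf DX^a\rangle .$$
Hence $W^a=\mathsf DX^a$. Second moments are bounded, so the convergence of $\hat\mu_n$ holds in $W_1$.

**Proof of (b).** First let $h$ be a tuple in $\mathcal B$. Let $j_n$ be the first $j\ge1$ with $d_j>\delta$, or $j_n=J$ if there is none. Take a limiting transition, and put $d=\|h(\omega')-h(\omega)\|$.

By (13), $d\le2\delta$. By the choice of $j_n$, either $\rho=0$ or $d\ge\delta$. Let
$$\mathsf s(h)=\|h(\omega')-Ph(\omega)\|=\big(\|h\|^2-\|Ph\|^2\big)^{1/2}.$$
Conditional expectation is the best predictor, so $\mathsf s(h)\le d$. Letting $\tilde h\to Ph$ in the limit of (14) gives $\mathsf s(h)\ge d/\sqrt2$.

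For a general tuple $h$, apply this to a tuple in $\mathcal B$ within distance $\delta/4$ of $h$. The map $\mathsf s$ is a seminorm bounded by $\|\cdot\|$. So $\mathsf s(h)\le3\delta$, and either $\rho=0$ or $\mathsf s(h)\ge\delta/4$. This proves Lemma 6. ∎

## A Reference probability results

**Fact A.1 (Gaussian tensors).** Let $\mathsf M(G)$ be $n^{-1/2}$ times the sum of the injective norms of the coefficient tensors. It is $Cn^{-1/2}$-Lipschitz and has bounded moments of every order. It is at most a constant $C_0$ with probability tending to one.

On any ball $\{\|x\|\le R\}$, both $\|\nabla H(x)\|$ and the Lipschitz constant of $\nabla H$ are at most $C_R\,\mathsf M(G)$. Moreover,
$$\sup_{x\in[-R,R]^n}\|\nabla H(x)-\nabla H_0(x)\|\to0\quad\text{in }L^2 .$$
These bounds follow from nets and Gaussian tail bounds. For the last one, $\langle u,\nabla(H-H_0)(x)\rangle$ has variance $O(n^{-2})$ when $\|u\|\le1$, and a net of size $e^{O(n\log n)}$ suffices.

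**Fact A.2 (Hermite expansion).** Let $F_k$ be the degree-$k$ Hermite component of $F$. Then
$$\epsilon:=\mathbb E|F(G)-F(G_\tau)|^2=2\sum_k(1-e^{-k\tau})\,\mathbb E|F_k|^2,\qquad\mathbb E|\partial F|^2=\sum_kk\,\mathbb E|F_k|^2 .$$
Consequently
$$\epsilon\le2\tau\,\mathbb E|\partial F|^2,\qquad \mathbb E|F-\mathsf T_\tau F|^2\le\epsilon,\qquad \tau\,\mathbb E|\partial\,\mathsf T_\tau F|^2\le\epsilon .$$

**Fact A.3 (Gaussian inequalities).** Let $a$ be a standard Gaussian vector.

(a) $\mathbb E|f-\mathbb Ef|^2\le\mathbb E|\partial f|^2$ and $\mathbb E|f-\mathbb Ef|\le C\,\mathbb E|\partial f|$.

(b) For a vector field $F$, $\ \mathbb E(a\cdot F-\operatorname{div}F)^2\le\mathbb E|F|^2+\mathbb E|\partial F|^2$.

(c) If a law $\pi$ has mean $m$, then $|m-\bar z|^2\le2\sigma^2\,\mathrm{KL}(\pi\|\mathsf N(\bar z,\sigma^2I))$.

**Fact A.4 (Gaussian observations [Eld20, EM22]).** Let $|\Theta|\le1$, and let $z$ be any side information. Let $b=\sqrt s\,\Theta+a$, where $a$ is an independent standard Gaussian vector. Then
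$$I(\Theta;b\mid z)\le\frac s2,\qquad \frac d{ds}\,\mathbb E\operatorname{tr}\mathrm{Cov}(\Theta\mid z,b)=-\mathbb E\,|\mathrm{Cov}(\Theta\mid z,b)|^2 .$$
In particular, $\mathbb E|\mathrm{Cov}(\Theta\mid z,b)|^2\le1/\kappa$ for some $s\in[0,\kappa]$.
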